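\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\rm(\arabic*)}

\numberwithin{equation}{section}
\numberwithin{section}{part}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\usepackage[hypertexnames=false]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\inv}{^{-1}}
\newcommand{\iso}{\cong}
\newcommand{\tensor}{\otimes}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
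\newcommand{\GE}{\mathrm{GE}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title[The projective line and elementary generation of $\SL_2$]%
{The projective line and elementary generation\\
of $\SL_2$ over Laurent polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  By the fundamental theorem of algebraic $K$-theory, a matrix of
  determinant~$1$ over $\bZ[t,t\inv]$ is a product of elementary
  matrices after stabilisation. In this paper it is shown that no
  stabilisation is needed even for $2\times2$ matrices; in
  particular, $\SL_2(\bZ[t,t\inv])$ is generated by four elements. For
  a field~$k$, the group $\SL_2(k[x,x\inv,t,t\inv])$ is generated by
  elementary matrices if and only if $k$ is finite of prime order, and
  it is finitely generated whenever $k$ is finite. This settles the
  two cases left open by \textsc{Bachmuth} and \textsc{Mochizuki}
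  in~1982. The proofs use the cohomology of rank~$2$ vector bundles on
  the projective line over a principal ideal domain.
\end{abstract}

\maketitle

\tableofcontents

\part*{Introduction}

\subsection*{Laurent polynomial rings and elementary matrices}

Let $R$ be a \textsc{Laurent} polynomial ring in finitely many
indeterminates over~$\bZ$ or over a field~$k$. The fundamental theorem
of \textsc{Bass}, \textsc{Heller} and \textsc{Swan}~\cite{BHS} implies
that the equality
\begin{equation*}
  \SL_n(R) = \E_n(R) \tag{$\dagger$}
\end{equation*}
holds in the limit $n\to\infty$, where $\E_n(R)$ is the group
generated by the elementary matrices. \textsc{Suslin}~\cite{Su} proved
it for every $n\geq3$.

The case $n=2$ is different. \textsc{Cohn}~\cite{Co} found
non-elementary matrices over the polynomial rings $\bZ[t]$ and
$k[x,t]$, and \textsc{Grunewald}, \textsc{Mennicke} and
\textsc{Vaserstein}~\cite{GMV} showed that $\SL_2(\bZ[t])$ has free
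quotients of every finite rank. \textsc{Cohn}'s matrices become
elementary when $t$ is inverted. Nevertheless, \textsc{Bachmuth} and
\textsc{Mochizuki}~\cite{BM} proved that $(\dagger)$ fails for $n=2$
if there are at least two indeterminates over~$\bZ$, or at least three
over a field. Since $k[t,t\inv]$ is a \textsc{Euclid}ean ring, this
left the rings
\begin{displaymath}
  \bZ[t,t\inv] \qquad\text{and}\qquad k[x,x\inv,t,t\inv] \ .
\end{displaymath}
To the best of my knowledge both cases have remained open, as has the
question whether $\SL_2(\bZ[t,t\inv])$ is finitely generated; see
\textsc{Abramenko}~\cite{Ab} for a discussion. The known finiteness
results for this group are negative. It is not finitely presented
(\textsc{Krsti\'c} and \textsc{McCool}~\cite{KM}), it is not of type
$\mathrm{FP}_2$ (\textsc{Bux} and \textsc{Wortman}~\cite{BW}), and its
second homology is not finitely generated
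(\textsc{Knudson}~\cite{Kn}).

\medbreak

Both cases will be decided in this paper.
\begin{enumerate}
\item \emph{We have $\SL_2(\bZ[t,t\inv]) = \E_2(\bZ[t,t\inv])$, and
    this group is generated by the four matrices}
  \begin{equation*}
    \begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
    \begin{pmatrix}1&0\\1&1\end{pmatrix},\quad
    \begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
    \begin{pmatrix}1&0\\t\inv&1\end{pmatrix} \tag{$\ddagger$}
  \end{equation*}
  (Theorem~\ref{thm:Z}).
\item \emph{For every finite field $\bF_q$ the group
    $\SL_2(\bF_q[x,x\inv,t,t\inv])$ is finitely generated. If $q$ is
    prime it is generated by elementary matrices}
  (Theorem~\ref{thm:finite}).
\item \emph{For every field~$k$ there is a surjective homomorphism
    from the group $\SL_2(k[x,x\inv,t,t\inv])$ to the additive group
    $k/\bZ$ which vanishes on elementary matrices}
  (Theorem~\ref{thm:obstruction}). Here $k/\bZ$ is the quotient of~$k$
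  by the image of~$\bZ$, so it is zero only if $k$ is finite of prime
  order.
\end{enumerate}

\medbreak

An invertible $2\times2$ matrix over $\bZ[t,t\inv]$ can be thought of
as a pair of trivial vector bundles on the projective line over~$\bZ$
which have been identified away from $0$ and~$\infty$. One bundle can
be turned into the other by modifications at $0$ and~$\infty$, but the
intermediate bundles will in general be non-trivial modulo some
primes. We measure this defect by the order of a cohomology group, and
show that the worst bundle in a chain of modifications can always be
avoided. The decisive step is an application of \textsc{Minkowski}'s
theorem on linear forms. Over a finite field that step is replaced by
a theorem of \textsc{Vaserstein} and \textsc{Liehl}. The homomorphism
in~(3) comes from a reciprocity law.

Several ingredients are borrowed. Modifications of bundles are
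described by trees as in \textsc{Serre}~\cite{Se}, and the actions of
$\SL_2(\bZ[t,t\inv])$ on these trees are used in \cite{Ab,BW,Kn}.
Vector bundles on the projective line over a \textsc{Euclid}ean domain
were studied by \textsc{Hanna}~\cite{Ha}. The inductions are instances
of the classical method of peak reduction, and the symbols
of~\S\ref{sec:symbols} are in the spirit of \textsc{Mennicke}
symbols~\cite{BMS}.

\subsection*{Motivation}

\textsc{H\"uttemann} and \textsc{Montgomery}~\cite{HM} treat vector
bundles on the projective line as diagrams of modules, with a
two-parameter family of twists, and prove the $K$-theoretical
splitting on which the fundamental theorem rests. We use their
description of bundles, twists and cohomology to find out how much of
the fundamental theorem holds without stabilisation. Our main tool is
the torsion module $H^1\big(\cY(-1,0)\big)$ of a generically trivial
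bundle~$\cY$, which is not detected by the class of~$\cY$ in~$K_0$.

\part{On vector bundles of rank two}

\section{Conventions and notation}

Throughout, $D$ is a principal ideal domain with field of
fractions~$F$, and
\begin{displaymath}
  R = D[t,t\inv] \ , \qquad M = R^2 \ , \qquad M_F = F[t,t\inv]^2 \ .
\end{displaymath}
A \emph{prime} is a prime ideal~$\fp$ of~$D$, the zero ideal included;
its residue field is~$\kappa(\fp)$. An element of a finitely generated
free $D$-module is \emph{primitive} if it is part of a basis. The
\emph{order} of a finitely generated torsion $D$-module is the product
of its elementary divisors, defined up to units.

We write $e_{12}(r)$ and $e_{21}(r)$ for the elementary matrices, and
$\GE_2(R)$ for the group generated by these and the invertible
diagonal matrices. Diagonal matrices normalise $\E_2(R)$, and those of
determinant~$1$ lie in it. Hence $\SL_2(R)=\E_2(R)$ if and only if
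$\GL_2(R)=\GE_2(R)$. The corresponding equalities hold for every
\textsc{Euclid}ean ring.

\section{Vector bundles and their modifications}
\label{sec:bundles}

\begin{definition}
  A \emph{positive lattice} is a module $Y^+ = M\cap W$, where $W$ is
  the $F[t]$-span of an $F[t,t\inv]$-basis of~$M_F$. \emph{Negative
    lattices}~$Y^-$ are defined in the same way with $F[t\inv]$ in
  place of~$F[t]$. A \emph{bundle} is a diagram of inclusions
  \begin{displaymath}
    \cY = \big(Y^- \longrightarrow M \longleftarrow Y^+\big) \ .
  \end{displaymath}
  Its \emph{twist} $\cY(i,j)$ has lattices $t^iY^-$ and $t^{-j}Y^+$.
  Its \emph{cohomology} modules are $H^0(\cY)=Y^-\cap Y^+$ and
  $H^1(\cY)=M/(Y^-+Y^+)$, and its \emph{fibres} are
  $\Lambda^+=Y^+/tY^+$ and $\Lambda^-=Y^-/t\inv Y^-$.
\end{definition}

For large~$N$ we have
\begin{equation}
  \label{eq:sandwich}
  t^ND[t]^2 \subseteq Y^+ \subseteq t^{-N}D[t]^2 \ , \quad
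  t^{-N}D[t\inv]^2 \subseteq Y^- \subseteq t^{N}D[t\inv]^2 \ .
\end{equation}
So $\Lambda^+$ is finitely generated. It embeds into $W/tW$ and spans
this space, hence is free of rank~$2$. The $D$-module $M/Y^+$ has an
ascending filtration by copies of~$\Lambda^+$ and is thus free as
well. The same holds on the negative side. Consequently, extension of
scalars to any $D$-algebra which is a principal ideal domain or a
field takes bundles to bundles. The cohomology of~$\cY$ consists of
the kernel and cokernel of the map
\begin{equation}
  \label{eq:finite}
  Y^-/t^{-N}D[t\inv]^2 \,\oplus\, Y^+/t^ND[t]^2 \longrightarrow
  M\big/\big(t^{-N}D[t\inv]^2+t^ND[t]^2\big)
\end{equation}
of finitely generated free modules, and this description is compatible
with extension of scalars.

Over the field $\kappa=\kappa(\fp)$ the theorem of \textsc{Birkhoff}
and \textsc{Grothendieck} (see~\cite{HaM}) provides a basis $e_1,e_2$
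of $\kappa[t,t\inv]^2$ and unique integers $a\geq b$ with
\begin{equation}
  \label{eq:normal}
  Y^+\tensor\kappa = \kappa[t]e_1\oplus\kappa[t]e_2 \ , \qquad
  Y^-\tensor\kappa = t^a\kappa[t\inv]e_1\oplus t^b\kappa[t\inv]e_2 \ .
\end{equation}
We call $(a,b)$ the \emph{type} and $g_\fp=g_\fp(\cY)=a-b$ the
\emph{gap} of~$\cY$ at~$\fp$. The \emph{degree} $a+b$ does not depend
on~$\fp$, as $a+b+2$ is the index of~\eqref{eq:finite}. In particular
all gaps of~$\cY$ have the same parity. Since $H^1$ of every twist
commutes with extension of scalars, we also have $g_\fp\geq g_0$.

If $g_\fp>0$ the line spanned by~$e_1$ is determined by~$\cY$, because
$e_1$ spans the global sections of $\cY(-a,0)\tensor\kappa$. The
images of $e_1$ and~$t^ae_1$ then span distinguished lines in
$\Lambda^+\tensor\kappa$ and $\Lambda^-\tensor\kappa$. A primitive
vector of~$\Lambda^\pm$ is \emph{special at~$\fp$} if its reduction
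lies in the distinguished line.

\begin{definition}
  For a primitive vector $v\in\Lambda^+$ let $Y^+_v$ be the preimage
  of~$Dv$ in~$Y^+$. This is a positive lattice, and replacing $Y^+$ by
  it yields the \emph{modification}~$\cY_v$. For primitive
  $w\in\Lambda^-$ we define $Y^-_w$ and~$\cY_w$ likewise, and we write
  $\cY_{v,w}$ for the result of both modifications.
\end{definition}

Modification commutes with extension of scalars. Positive lattices
modulo powers of~$t$, joined by an edge when one is a modification of
the other, form a tree~$T^+$. It is the \textsc{Bruhat}--\textsc{Tits}
tree of the $t$-adic valuation on~$F(t)$ \cite[\S II.1]{Se}. Negative
lattices form a tree~$T^-$. Thus bundles modulo twisting are the
vertices of the square complex
\begin{displaymath}
  X = T^-\times T^+ \ ,
\end{displaymath}
on which $\GL_2(R)$ acts preserving all gaps.

\begin{lemma}
  \label{lem:gap}
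  A modification changes $g=g_\fp$ by~$\pm1$. If $g>0$, then the gap
  increases if and only if the vector used is special at~$\fp$.
  Moreover, for $g>0$ the gap of~$\cY_{v,w}$ is $g+2$, $g$ or $|g-2|$
  according as two, one or none of the vectors $v$ and~$w$ are special
  at~$\fp$.
\end{lemma}

\begin{proof}
  We work with~\eqref{eq:normal}. If $v$ is a multiple of~$e_1$ the
  new positive lattice has basis $e_1,te_2$, and the new type is
  $(a,b-1)$. Otherwise $v$ is a multiple of $e_2+ze_1$ with
  $z\in\kappa$. Replacing $e_2$ by this vector
  preserves~\eqref{eq:normal}, since $a\geq b$. The new lattice then
  has basis $te_1,e_2$, and the new exponents are $a-1$ and~$b$. If
  the gap is positive before and after the modification, the
  distinguished line in $\Lambda^-\tensor\kappa$ is unchanged. The
  negative side is symmetric, and the last claim follows by performing
  the two modifications in turn.
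\end{proof}

\begin{lemma}
  \label{lem:nowhere}
  We have $g_\fp=g_0$ for almost all~$\fp$. Each of the two fibres
  contains a primitive vector which is not special at any prime of
  positive gap.
\end{lemma}

\begin{proof}
  A basis as in~\eqref{eq:normal} over~$F$ is a basis of $M[1/f]$ for
  some non-zero $f\in D$, and it reduces to such a basis at every
  prime not containing~$f$. This proves the first claim. Choose a
  basis $u,u'$ of the fibre, with $u$ special at the prime~$0$ in case
  $g_0>0$. No vector $u'+zu$, with $z\in D$, is special at a prime not
  containing~$f$. At each of the finitely many other primes at most
  one residue class of~$z$ has to be avoided, which is possible by the
  Chinese remainder theorem.
\end{proof}

\section{Frames, conductors and cusps}

\begin{definition}
  A \emph{frame} is the $F$-span $V$ of an $F[t,t\inv]$-basis
  of~$M_F$. Its bundle $\cY=\cY_V$ has the lattices $Y^+=M\cap V[t]$
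  and $Y^-=M\cap V[t\inv]$. The frame is \emph{trivial} if it is
  spanned by an $R$-basis of~$M$.
\end{definition}

The bundles of frames are precisely those of type $(0,0)$ over~$F$. We
identify $V$ with~$tV$, so that frames are the vertices of~$X$ with
$g_0=0$. For a frame~$V$ we put
\begin{displaymath}
  H = H^1\big(\cY(-1,-1)\big) = M/(t\inv Y^-+tY^+) \ , \qquad
  \cC(V) = H^1\big(\cY(-1,0)\big) \ .
\end{displaymath}
Taking constant terms in $M_F=\bigoplus_j t^jV$ identifies
$H\tensor F$ with~$V$. The fibres $\Lambda^\pm$ embed into~$H$, and
also into~$V$, where they are $D$-lattices. We have
$H/\Lambda^+=\cC(V)$, and multiplication by~$t$ yields
$\cC(V)\iso H/\Lambda^-$. This is a torsion module, and we call its
order $c(V)$ the \emph{conductor} of~$V$. From~\eqref{eq:normal} we
read off that
\begin{equation}
  \label{eq:rank}
  g_\fp(V) = 2\dim\big(\cC(V)\tensor\kappa(\fp)\big) \ .
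\end{equation}

As $\Lambda^+$ and~$\Lambda^-$ have the same index in~$H$, they have
the same second exterior power inside $\bigwedge^2V$. For $v,w\in V$
let $\langle v,w\rangle\in F$ be the quotient of $v\wedge w$ by a
generator of this module.

\begin{lemma}
  \label{lem:trivial}
  A frame $V$ is trivial if and only if $c(V)$ is a unit. In that case
  $\Lambda^+=\Lambda^-=M\cap V$.
\end{lemma}

\begin{proof}
  Suppose that $c(V)$ is a unit, so that $M=Y^-+tY^+$. Write a given
  $y\in Y^+$ as $y'+y''$ accordingly. Then
  $y'\in Y^-\cap Y^+=M\cap V$, and $y'$ is the constant term of~$y$.
  So the lowest coefficient of any element of~$M$ lies in $M\cap V$,
  and by induction all coefficients do. Hence
  $M=\bigoplus_j t^j(M\cap V)$. The other assertions are clear.
\end{proof}

A \emph{cusp} is a one-dimensional subspace $L$ of~$F(t)^2$. It is
\emph{incident} with the frame~$V$ if $L\cap V\neq0$. The cusps
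incident with~$V$ correspond bijectively to the lines in~$V$, and we
speak of the cusp of a non-zero vector of~$V$.

\begin{definition}
  Let $V$ be a frame, and let $v\in\Lambda^+$ and $w\in\Lambda^-$ be
  primitive and linearly independent in~$V$. The passage to the frame
  \begin{displaymath}
    V' = Fv + F\,tw
  \end{displaymath}
  is called the \emph{move} $(v,w)$. We say that it is a move
  \emph{along} the cusp of~$v$ and along the cusp of~$w$, and that it
  \emph{joins} these two cusps.
\end{definition}

Both cusps are incident with~$V'$, and the move from~$V'$ along the
same two cusps, with their r\^oles exchanged, leads back to~$V$.

\begin{proposition}
  \label{prop:move}
  The frame $V'$ represents the vertex $\cY_{v,w}$ of~$X$, and
  \begin{displaymath}
    \cC(V') = H/(Dv+Dw) \ , \qquad c(V') = \langle v,w\rangle\,c(V) \ .
  \end{displaymath}
\end{proposition}

\begin{proof}
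  The lattices of~$V'$ are $Y^+_v$ and~$tY^-_w$. Hence
  $\cC(V')=M/(Y^-_w+Y^+_v)=H/(Dv+Dw)$. The order of this module is
  $\langle v,w\rangle$ times that of~$H/\Lambda^+$.
\end{proof}

If $v$ and~$w$ are linearly dependent then $g_0(\cY_{v,w})=2$. So two
frames are opposite corners of a square of~$X$ precisely if they are
related by a move.

\medbreak

Suppose now that $D$ is \textsc{Euclid}ean. A cusp is
\emph{unimodular} if it is spanned by the first column of some
$\gamma\in\GL_2(R)$. This determines $\gamma$ up to a triangular
factor on the right, so the coset $\gamma\,\GE_2(R)$ depends only on
the cusp. We call it the \emph{label} of the cusp. The group
$\GL_2(D)=\GE_2(D)$ acts transitively on the lines in~$F^2$. Therefore
\emph{all cusps incident with the trivial frame $\gamma F^2$ are
  unimodular with label $\gamma\,\GE_2(R)$}, and we call this coset
the label of the frame.

\part{The projective line over the integers}

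In this part $D=\bZ$. Conductors are taken to be positive integers, so
that a move $(v,w)$ multiplies the conductor by
$|\langle v,w\rangle|$. Our aim is to extend the labels from trivial
frames to all frames in such a way that frames incident with a common
cusp have equal labels.

\section{Descending moves}

A move is a \emph{tie} if it does not change the conductor. A cusp~$L$
incident with~$V$ is \emph{level} at~$V$ if
$L\cap\Lambda^+=L\cap\Lambda^-$ inside~$V$. In that case
$\langle v,w\rangle$ is an integer for every move $(v,w)$ along~$L$.
Completing a generator of $L\cap\Lambda^\pm$ to a basis of
$\Lambda^-$ or of~$\Lambda^+$ shows that there are ties along~$L$ with
$v\in L$, and ties with $w\in L$.

\begin{definition}
  The \emph{height} of a trivial frame is $(1,0)$. The height of a
  non-trivial frame~$V$ is $\big(c(V),g_p(V)\big)$, where $p$ is the
  least prime divisor of~$c(V)$. Heights are ordered
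  lexicographically. A cusp incident with a non-trivial frame~$V$ is
  \emph{active} at~$V$ if some move from~$V$ along it is
  \emph{descending}, that is, lowers the height. Otherwise it is
  \emph{passive} at~$V$.
\end{definition}

For the rest of this section $V$ is non-trivial, and the word
``special'' refers to the prime~$p$. Note that $g_p(V)\geq2$
by~\eqref{eq:rank}. By Lemma~\ref{lem:gap}, a tie $(v,w)$ is
descending if and only if neither $v$ nor~$w$ is special.

\begin{lemma}
  \label{lem:passive}
  A cusp~$L$ incident with~$V$ is passive if and only if it is level
  and the generator of $L\cap\Lambda^\pm$ is special both
  in~$\Lambda^+$ and in~$\Lambda^-$.
\end{lemma}

\begin{proof}
  The condition is sufficient by the remarks above. For the converse
  let $v$ and~$w_0$ generate $L\cap\Lambda^+$ and $L\cap\Lambda^-$,
  write $v=rw_0$, and extend $w_0$ to a basis $w_0,w$ of~$\Lambda^-$.
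  Then $|\langle v,w\rangle|=|r|$. So $L$ is active if $|r|<1$, and by
  symmetry also if $|r|>1$. Let $|r|=1$ and suppose that $v$ is not
  special. One of $w$ and $w+w_0$ is not special, and this gives a
  descending tie along~$L$. The same argument applies if $w_0$ is not
  special.
\end{proof}

The next lemma, due to \textsc{Minkowski}~\cite{Mi}, is the point at
which the \textsc{Archimed}ean absolute value is essential.

\begin{lemma}
  \label{lem:Minkowski}
  Let $\Lambda\subset\bR^2$ be a lattice of covolume~$1$ with no
  non-zero point in the open square $(-1,1)^2$. Then $(1,0)$ or
  $(0,1)$ is a primitive vector of~$\Lambda$.
\end{lemma}

\begin{proof}
  By the theorem on linear forms, $\Lambda$ has non-zero points in
  $[-1,1]\times(-1,1)$ and in $(-1,1)\times[-1,1]$. Up to sign they
  are $(1,y)$ and $(z,1)$ with $|y|,|z|<1$. Their determinant $1-yz$
  is an integer, so $yz=0$. The resulting vector is primitive by the
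  hypothesis on the open square.
\end{proof}

\begin{proposition}
  \label{prop:active}
  There are active cusps at~$V$, and any two of them are connected by
  a chain of cusps in which consecutive members are joined by a
  descending move from~$V$.
\end{proposition}

\begin{proof}
  Consider the \textsc{Farey} graph of~$\Lambda^+$. Its vertices are
  the lines in~$V$, and two lines are adjacent if they are spanned by
  a basis of~$\Lambda^+$. The graph is connected, and the neighbours
  of any vertex form a doubly infinite path. Hence \emph{the graph
    stays non-empty and connected if a set of pairwise non-adjacent
    vertices is removed}.

  Suppose first that $\Lambda^+\neq\Lambda^-$. No basis of either
  lattice spans two level lines, for otherwise one lattice would
  contain the other, and they have equal covolume. So the lines which
  are not level form a non-empty connected subgraph, and they are
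  active by Lemma~\ref{lem:passive}. Let $v,v'$ be a basis
  of~$\Lambda^+$ spanning two such lines. We apply
  Lemma~\ref{lem:Minkowski} to~$\Lambda^-$ in the coordinates given by
  this basis, and obtain a primitive vector
  \begin{displaymath}
    w = yv+y'v' \in\Lambda^- \qquad\text{with}\qquad |y|,|y'|<1 \ .
  \end{displaymath}
  We have $|\langle v,w\rangle|=|y'|$. So either $w$ spans the same
  line as~$v$, or $(v,w)$ is a descending move. The same holds
  for~$v'$. This connects all the lines which are not level. Finally,
  a descending move along a level line is a tie, so its two vectors
  form a basis of $\Lambda^+$ or of~$\Lambda^-$. It therefore joins
  the level line to one which is not level.

  Suppose now that $\Lambda^+=\Lambda^-=\Lambda$, and let
  $\sigma^+,\sigma^-$ be the two distinguished lines in
  $\Lambda/p\Lambda$. An ordered basis $(v,w)$ of~$\Lambda$ is a
  descending move if and only if $v$ does not reduce into~$\sigma^+$
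  and $w$ does not reduce into~$\sigma^-$. If $\sigma^+\neq\sigma^-$,
  every basis has this property in at least one of its two orders, and
  we are done. If $\sigma^+=\sigma^-$, the passive lines are those
  reducing to~$\sigma^+$. They are pairwise non-adjacent, and every
  edge between two of the remaining lines is a descending move.
\end{proof}

\begin{lemma}
  \label{lem:tie}
  Let $L$ be passive at~$V$, and let $V'$ be obtained from~$V$ by a
  tie joining $L$ to a cusp~$L'$. Then $V'$ has the same height
  as~$V$, and $L'$ is active both at~$V$ and at~$V'$.
\end{lemma}

\begin{proof}
  By symmetry we may assume that the tie is $(v,w)$ with $v\in L$.
  The vector~$v$ is special in both fibres, and $v,w$ is a basis
  of~$\Lambda^-$. So $w$ is not special, and $L'$ is active at~$V$ by
  Lemma~\ref{lem:passive}. By Lemma~\ref{lem:gap} we have
  $g_p(V')=g_p(V)$ and $g_p(\cY_w)=g_p(V)-1$. Up to a twist, $\cY_w$
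  is the modification of~$\cY_{V'}$ given by the vector of the
  positive fibre which lies in~$L'$. As the gap decreases, this vector
  is not special. Hence $L'$ is active at~$V'$.
\end{proof}

\section{Frames incident with a fixed cusp}

\begin{definition}
  A \emph{floor} for a cusp~$L$ is a non-empty set of frames incident
  with~$L$, closed under ties along~$L$, such that $L$ is level at
  each of its members.
\end{definition}

\begin{proposition}
  \label{prop:floor}
  Any two floors for~$L$ have a member in common.
\end{proposition}

\begin{proof}
  As $R$ is factorial, $L\cap M=Re$ for a vector~$e$ with coprime
  entries. Choose $f\in M_\bQ$ with $\det(e,f)=1$. The frames incident
  with~$L$ are the spaces
  \begin{displaymath}
    V(n,u) = \bQ\,t^ne+\bQ\,(f+ue) \ , \qquad
    n\in\bZ \ ,\ u\in\bQ[t,t\inv] \ ,
  \end{displaymath}
  where $n$ is unique and $u$ is unique modulo~$\bQ t^n$. The moves
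  along~$L$ are those between $V(n,u)$ and $V(n-1,u)$, for all $n$
  and~$u$. The positive lattice $Y^+(n,u)$ depends only on~$n$ and the
  part $u_{<n}$ of~$u$ in degrees less than~$n$. The negative lattice
  depends only on $n$ and~$u_{>n}$. Call $V(n,u)$
  \emph{plus-primitive} if $t^ne$ is primitive in~$\Lambda^+$, and
  \emph{minus-primitive} if $t^ne$ is primitive in~$\Lambda^-$.

  The image $J=J(n,u)$ of $Y^+(n,u)$ under $\det(e,\,\cdot\,)$ is an
  ideal of~$\bZ[t]$ which contains a non-zero integer, and the kernel
  is $\bZ[t]\,t^ne$. Reduction modulo~$t$ yields an exact sequence
  \begin{displaymath}
    0\longrightarrow\bZ\,t^ne\longrightarrow\Lambda^+
    \longrightarrow J/tJ\longrightarrow0 \ .
  \end{displaymath}
  The torsion subgroup of $J/tJ$ is $(J\cap t\bZ[t])/tJ$. So $V(n,u)$
  is plus-primitive if and only if $J$ equals the larger ideal
  $(J:t)$. On the other hand, $tY^+(n-1,u)$ consists of those
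  $y\in Y^+(n,u)$ with $\det(e,y)\in t\bZ[t]$, so that
  $J(n-1,u)=(J:t)$. Since $\bZ[t]$ is \textsc{Noether}ian we conclude:
  \begin{enumerate}
  \item \emph{Moves along~$L$ which decrease~$n$ preserve
      plus-primitivity, and any infinite sequence of such moves reaches
      a plus-primitive frame.}
  \end{enumerate}
  By symmetry:
  \begin{enumerate}[resume]
  \item \emph{Moves along~$L$ which increase~$n$ preserve
      minus-primitivity.}
  \end{enumerate}

  Let $V$ belong to a floor. There is an infinite sequence of ties
  along~$L$ which starts at~$V$ and decreases~$n$. By~(1) it reaches a
  plus-primitive frame. This frame is minus-primitive as well, since
  $L$ is level there. Retracing the sequence we see from~(2) that $V$
  is minus-primitive, and hence also plus-primitive. So all members of
  a floor have both properties. Conversely, if two frames with both
  properties are related by a move along~$L$, then $L$ is level at
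  each of them. Each conductor is then an integral multiple of the
  other, and the move is a tie.

  Now let $\cK$ and~$\cK'$ be floors. Choose an infinite sequence of
  ties $V_n=V(n,u_n)$ in~$\cK$ with $n\to\infty$, and an infinite
  sequence of ties $V'_n=V(n,u'_n)$ in~$\cK'$ with $n\to-\infty$.
  There are formal series $\xi\in\bQ((t))$ and $\eta\in\bQ((t\inv))$
  with $(u_n)_{<n}=\xi_{<n}$ and $(u'_n)_{>n}=\eta_{>n}$. Moreover,
  $(u_n)_{>n}=0$ for $n\gg0$, and $(u'_n)_{<n}=0$ for $n\ll0$. The
  frames
  \begin{displaymath}
    U_n = V(n,\,\xi_{<n}+\eta_{>n}) \ , \qquad n\in\bZ \ ,
  \end{displaymath}
  thus satisfy $U_n=V_n$ for $n\gg0$ and $U_n=V'_n$ for $n\ll0$.
  Consecutive ones are related by a move along~$L$. By (1) and~(2)
  they are all plus-primitive and minus-primitive, so these moves are
  ties. Hence all the~$U_n$ lie in~$\cK$, and $\cK$ meets~$\cK'$.
\end{proof}

\section{The generation result}

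\begin{theorem}
  \label{thm:Z}
  For $R=\bZ[t,t\inv]$ we have $\SL_2(R)=\E_2(R)$. This group is
  generated by the four matrices~$(\ddagger)$.
\end{theorem}

\begin{proof}
  We assign a label $\lambda(V)\in\GL_2(R)/\GE_2(R)$ to every frame,
  by induction on the height~$h$, so that the following holds:
  \begin{enumerate}
  \item[$(*_h)$] \emph{Frames of height at most~$h$ which are incident
      with a common cusp have the same label.}
  \end{enumerate}
  Trivial frames have been labelled already, and the condition holds
  for them. Let $h$ be a larger height, and suppose that all frames of
  height less than~$h$ have been dealt with. Call a cusp~$L$
  \emph{old} if it is incident with one of these frames, and let
  $\lambda(L)$ be their common label.

  Let $V$ have height~$h$. Every active cusp at~$V$ is old. Two cusps
  joined by a descending move from~$V$ are incident with a common
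  frame of smaller height, so they have the same label. By
  Proposition~\ref{prop:active} all active cusps at~$V$ have the same
  label, and we define $\lambda(V)$ to be this label.

  To verify~$(*_h)$, fix a cusp~$L$ and a frame~$V$ of height~$h$
  incident with it. Let $\cK(V)$ be the set of frames obtained
  from~$V$ by a possibly empty sequence of ties along~$L$, each
  starting from a frame at which $L$ is passive. By
  Lemma~\ref{lem:tie}, all members of~$\cK(V)$ have height~$h$ and
  label~$\lambda(V)$. There are two possibilities. If $L$ is active at
  some member of~$\cK(V)$, then $L$ is old and
  $\lambda(V)=\lambda(L)$. If not, then $\cK(V)$ is a floor by
  Lemma~\ref{lem:passive}.

  If $L$ is not old, the second possibility holds for every~$V$. Any
  two of the sets~$\cK(V)$ meet by Proposition~\ref{prop:floor}, so
  the labels $\lambda(V)$ agree.

  If $L$ is old, the frames of least height among those incident
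  with~$L$ form a floor. Indeed, if they are trivial this follows from
  Lemma~\ref{lem:trivial}. If they are not, $L$ is passive at each of
  them, and Lemmas~\ref{lem:passive} and~\ref{lem:tie} apply. This
  floor is disjoint from~$\cK(V)$, since its members have height less
  than~$h$. By Proposition~\ref{prop:floor} the set $\cK(V)$ is not a
  floor, and so $\lambda(V)=\lambda(L)$. This completes the induction.

  The ring $\bQ[t,t\inv]$ is \textsc{Euclid}ean, so its group $\GL_2$
  is generated by upper and lower triangular matrices. For any
  $\gamma$ in this group and any such generator~$\beta$, the frames
  $\gamma\bQ^2$ and $\gamma\beta\bQ^2$ are incident with a common
  cusp. Hence all frames have the same label. Applied to trivial
  frames, this says that $\GL_2(R)=\GE_2(R)$.

  Finally, put $\omega(u)=e_{12}(u)e_{21}(-u\inv)e_{12}(u)$. The group
  generated by~$(\ddagger)$ contains $\omega(1)$ and
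  $\omega(t)\omega(1)\inv=\mathrm{diag}(t,t\inv)$. Conjugating
  $e_{12}(1)$ and $e_{12}(t)$ by these matrices produces all the
  $e_{12}(t^n)$ and $e_{21}(\pm t^n)$, which generate~$\E_2(R)$.
\end{proof}

\part{The projective line over a Laurent polynomial ring}

\section{Vector bundles with small gaps}

In this section $D$ is again an arbitrary principal ideal domain.

\begin{definition}
  The \emph{core} $X_0$ is the full subcomplex of~$X$ spanned by the
  vertices all of whose gaps equal~$1$, called its \emph{odd}
  vertices, and by the frames all of whose gaps are at most~$2$.
\end{definition}

\begin{proposition}
  \label{prop:core}
  The core is connected.
\end{proposition}

\begin{proof}
  Put $G(\cY)=\max_\fp g_\fp(\cY)$. This function changes by~$\pm1$
  along each edge of~$X$. A vertex lies outside the core if and only
  if $G\geq3$ or $G=g_0=2$. Given a path in~$X$ between vertices of
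  the core, choose a vertex~$\cY$ on it, outside the core, for which
  $G=G(\cY)$ is maximal. Its two neighbours on the path have value
  $G-1$. By induction it suffices to connect them through vertices of
  value less than~$G$.

  Choose $v^*\in\Lambda^+$ and $w^*\in\Lambda^-$ as in
  Lemma~\ref{lem:nowhere}, so that $\cY_{v^*}$ and $\cY_{w^*}$ have
  value $G-1$. Let $v\in\Lambda^+$ be any primitive vector with
  $G(\cY_v)=G-1$. It is not special at any prime of gap~$G$. By
  Lemma~\ref{lem:gap}, the gap of $\cY_{v,w^*}$ at~$\fp$ is $G-2$ if
  $g_\fp=G$, at most~$g_\fp$ if $0<g_\fp<G$, and at most~$2$ if
  $g_\fp=0$. In the last case $g_0=0$ and $G$ is even, so $G\geq4$.
  Thus $G(\cY_{v,w^*})<G$, and $\cY_v$ is connected to~$\cY_{w^*}$ in
  the required way. This applies in particular to $v=v^*$. By
  symmetry, every $\cY_w$ of value $G-1$ is connected to~$\cY_{v^*}$.
\end{proof}

\begin{lemma}
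  \label{lem:adapted}
  Let $V$ be a frame in the core, with conductor~$c$. Then $H$ has a
  basis with respect to which
  \begin{displaymath}
    H = D\oplus D \ , \qquad \Lambda^+=D\oplus cD \ , \qquad
    \Lambda^-=cD\oplus D \ .
  \end{displaymath}
  The neighbours of~$V$ in the core are the modifications given by
  those vectors of~$\Lambda^\pm$ which are primitive in~$H$.
\end{lemma}

\begin{proof}
  By~\eqref{eq:rank} we have $H/\Lambda^\pm\iso D/cD$. At a prime not
  containing~$c$, the maps
  $\Lambda^\pm\tensor\kappa\to H\tensor\kappa$ are isomorphisms. At a
  prime containing~$c$ the type is $(1,-1)$, and $H\tensor\kappa$ has
  the basis $e_2,t\inv e_2$ in the notation of~\eqref{eq:normal}. The
  two fibres map onto the lines spanned by these two vectors, and the
  kernels are the distinguished lines. Together with
  Lemma~\ref{lem:gap} this proves the last claim. It also shows that
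  $H$ is free of rank~$2$ and that $H=\Lambda^++\Lambda^-$.

  It follows that $H/cH\to H/\Lambda^-\oplus H/\Lambda^+$ is onto, and
  hence bijective. So $H/cH$ is the direct sum of $\Lambda^+/cH$ and
  $\Lambda^-/cH$, each free of rank~$1$ over $D/cD$. Choose generators
  whose determinant is~$1$ with respect to some basis of~$H$. They
  lift to a basis of~$H$ because $\SL_2(D)\to\SL_2(D/cD)$ is onto.
\end{proof}

We call such a basis \emph{adapted}, and we call the vectors
of~$\Lambda^\pm$ which are primitive in~$H$ \emph{regular}. Let
$v=(a,cy)\in\Lambda^+$ and $w=(cz,d)\in\Lambda^-$ be regular, and
assume that they are linearly independent (this is automatic unless
$c$ is a unit). By Proposition~\ref{prop:move} the move $(v,w)$ leads
to a frame~$V'$ with cyclic module~$\cC(V')$. So $V'$ lies in the
core, and
\begin{equation}
  \label{eq:new}
  c(V') = ad-c^2yz \equiv ad \pmod{c^2} \ .
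\end{equation}
In particular $c(V')$ is coprime to~$c$.

Every odd vertex has a cusp attached to it, namely the line spanned by
the vector~$e_1$ of~\eqref{eq:normal} over~$F$. If the vertex is a
modification of a frame by a vector~$v$, on either side, this is the
cusp of~$v$. By Lemmas~\ref{lem:nowhere} and~\ref{lem:trivial} every
odd vertex is a modification of a trivial frame on the positive side.
Let $o$ be the modification of the frame~$F^2$ by
$(1,0)\in\Lambda^+$. It follows that \emph{the odd vertices are the
  translates $\gamma o$ with $\gamma\in\GL_2(R)$, and the cusp
  of~$\gamma o$ is spanned by the first column of~$\gamma$}. In
particular the cusps of regular vectors are unimodular.

\section{Finite fields}

Let $D=\bF_q[x,x\inv]$, where $q$ is a power of the prime number~$p$.
We use the following special case of a theorem of
\textsc{Vaserstein}~\cite{Va}, whose proof was completed by
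\textsc{Liehl}~\cite{Li}. The ring~$D$ is of arithmetic type and has
infinitely many units, and the obstruction group $SK_1(D,c^2D)$
vanishes in positive characteristic~\cite{BMS}.

\begin{theorem}[\textsc{Vaserstein}, \textsc{Liehl}]
  \label{thm:VL}
  For non-zero $c\in D$, the group generated by $e_{12}(cD)$ and
  $e_{21}(cD)$ consists of all matrices in $\SL_2(D)$ whose
  off-diagonal entries lie in~$cD$ and whose diagonal entries are
  congruent to~$1$ modulo~$c^2$.\qed
\end{theorem}

Let $\Gamma$ be a subgroup of $\GL_2(R)$ containing $\GE_2(R)$. We
call a non-zero element $c\in D$ \emph{good} (for~$\Gamma$) if, at
every frame in the core with conductor~$c$, the labels of the cusps of
all regular vectors have the same image in $\GL_2(R)/\Gamma$. Units
are good. If all non-zero elements are good, then the cusps of all odd
vertices have the same label modulo~$\Gamma$ by
Proposition~\ref{prop:core}, and so $\Gamma=\GL_2(R)$.

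\begin{lemma}
  \label{lem:good}
  Only finitely many labels occur among the cusps of the regular
  vectors at a frame in the core. If the good elements coprime to~$c$
  generate $(D/c^2D)^\times$, then $c$ is good.
\end{lemma}

\begin{proof}
  Fix a frame in the core with conductor~$c$, and an adapted basis.
  Let $\Gamma_c\subseteq\SL_2(D)$ be the group of matrices with
  off-diagonal entries in~$cD$. The columns $v,w$ of any
  $\beta\in\Gamma_c$ are regular vectors in $\Lambda^+$
  and~$\Lambda^-$, and every regular vector occurs in this way. The
  move $(v,w)$ leads to a trivial frame, by~\eqref{eq:new}. So the
  cusps of the two columns have the same label~$\lambda(\beta)$.

  Right multiplication by $e_{12}(cD)$ or by $e_{21}(cD)$ preserves
  one of the columns. By Theorem~\ref{thm:VL}, therefore,
  $\lambda(\beta)$ depends only on the image $a\in(D/c^2D)^\times$ of
  the upper left entry of~$\beta$, and we denote it by~$\lambda(a)$.
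  This proves the first claim. A regular vector of~$\Lambda^-$ with
  second coordinate~$d$ has label~$\lambda(d\inv)$.

  Let $n$ be good and coprime to~$c$. The vector $w'=cv+nw$ is regular
  in~$\Lambda^-$, and its second coordinate is congruent to $na\inv$
  modulo~$c^2$. The move $(v,w')$ leads to a frame in the core of
  conductor~$n$, which is adjacent to the odd vertices $\cY_v$
  and~$\cY_{w'}$. Hence $\lambda(a)$ and $\lambda(an\inv)$ agree
  modulo~$\Gamma$ for every~$a$, and the second claim follows.
\end{proof}

\begin{lemma}
  \label{lem:generate}
  Let $c\in\bF_q[x]$ be irreducible of degree $n\geq2$. Then the
  non-zero polynomials of degree less than~$n$ generate
  $(D/c^2D)^\times$.
\end{lemma}

\begin{proof}
  Let $\alpha$ be a root of~$c$, and let $K=\bF_q(\alpha)$ have $p^N$
  elements. The map
  $f\mapsto\big(f(\alpha),f'(\alpha)/f(\alpha)\big)$ is an isomorphism
  from $(D/c^2D)^\times$ to $K^\times\times K$. The two factors have
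  coprime orders, and our polynomials map onto the first. So it
  suffices to show that their images generate the second.

  Define $\partial\colon K\to K$ by
  $\partial\big(f(\alpha)\big)=f'(\alpha)$ for $\deg f<n$. This map is
  additive, so $\partial(z)=\sum_{j=0}^{N-1}b_jz^{p^j}$ with
  $b_j\in K$. If the elements $\partial(z)/z$ do not generate~$K$,
  there is a non-zero $y\in K$ such that
  \begin{displaymath}
    0 = \mathrm{Tr}_{K/\bF_p}\big(y\,\partial(z)/z\big)
    = \sum_{i,j=0}^{N-1}(yb_j)^{p^i}z^{p^{i+j}-p^i}
    \qquad\text{for all } z\in K^\times \ .
  \end{displaymath}
  The numbers $p^l-p^i$, for $0\leq i,l<N$ and $i\neq l$, are non-zero
  and pairwise distinct modulo $p^N-1$. Indeed, the two sides of a
  congruence $p^l+p^{i'}\equiv p^{l'}+p^i$ lie between $2$ and~$p^N$
  and are thus equal, and a sum of two powers of~$p$ determines its
  summands. By linear independence of characters, $b_j=0$ for all
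  $j\neq0$. This contradicts $\partial(1)=0$ and $\partial(\alpha)=1$.
\end{proof}

\begin{theorem}
  \label{thm:finite}
  For $R=\bF_q[x,x\inv,t,t\inv]$ the group $\SL_2(R)$ is finitely
  generated. If $q$ is prime then $\SL_2(R)=\E_2(R)$.
\end{theorem}

\begin{proof}
  Suppose that the elements $x-\alpha$, for $\alpha\in\bF_q^\times$,
  are good for~$\Gamma$. By Lemmas~\ref{lem:good}
  and~\ref{lem:generate} and induction on the degree, all irreducible
  polynomials are good. By Lemma~\ref{lem:good} again, all non-zero
  elements of~$D$ are good, and so $\Gamma=\GL_2(R)$.

  If $q=p$, the group
  $\big(D/(x-\alpha)^2D\big)^\times\iso\bF_p^\times\times\bF_p$ is
  generated by the units of~$D$. So $x-\alpha$ is good for
  $\Gamma=\GE_2(R)$, which proves the second claim.

  In general, a frame in the core of conductor~$c$ is related to a
  trivial frame by a single move, as we saw in the proof of
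  Lemma~\ref{lem:good}. Up to the action of $\GL_2(R)$ it thus arises
  from~$F^2$ by a move with $v=(1,0)$ and $w=(b,c)$, where $b$ matters
  only modulo~$c$. So the frames in the core with conductor of the
  form $x-\alpha$ fall into finitely many orbits. For a representative
  of each orbit let $\gamma_i\,\GE_2(R)$ be the finitely many labels
  of Lemma~\ref{lem:good}. Let $\Gamma$ be generated by $\GE_2(R)$ and
  all the resulting elements $\gamma_i\inv\gamma_j$. As labels are
  equivariant, every $x-\alpha$ is good for~$\Gamma$, and thus
  $\Gamma=\GL_2(R)$.

  The group $\GE_2(R)$ is finitely generated, since $R^\times$ is
  finitely generated and generates~$R$ additively. So $\GL_2(R)$ is
  finitely generated. The product of $\SL_2(R)$ with the group of
  scalar matrices has finite index in it, and the two factors have
  finite intersection. Hence $\SL_2(R)$ is finitely generated as well.
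\end{proof}

\section{Symbols}
\label{sec:symbols}

\begin{definition}
  A \emph{symbol} on a principal ideal domain~$D$, with values in an
  \textsc{abel}ian group~$A$, assigns an element $[c,n]\in A$ to each
  pair of coprime non-zero elements of~$D$. It is required to be
  unchanged when $c$ or~$n$ is multiplied by a unit, and to satisfy:
  \begin{enumerate}
  \item the map $n\mapsto[c,n]$ is induced by a homomorphism
    $(D/c^2D)^\times\to A$;
  \item $[c,n]+[n,c]=0$.
  \end{enumerate}
\end{definition}

Given a symbol, choose an adapted basis for each frame~$V$ in the
core, and write $c=c(V)$. Give the oriented edge from~$V$ to~$\cY_v$
the value $\varphi_V(v)=[c,a]$ if $v=(a,cy)\in\Lambda^+$, and give the
edge from~$V$ to~$\cY_w$ the value $\varphi_V(w)=-[c,d]$ if
$w=(cz,d)\in\Lambda^-$. For trivial~$V$ all values are zero. This
defines a $1$-cochain on~$X_0$, and by~\eqref{eq:new} we have
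\begin{equation}
  \label{eq:difference}
  \varphi_V(v)-\varphi_V(w) = \big[c(V),c(V')\big]
\end{equation}
for every move $(v,w)$ from $V$ to~$V'$ with regular vectors.

The \emph{integral} of a path in~$X_0$ between odd vertices is the
value of the cochain on the path. By inserting edges which are
immediately retraced, we can arrange that whenever the path passes
through a frame~$V$, its two edges at~$V$ are given by the vectors of
a move. We then say that the path is \emph{prepared}, and its integral
is a sum of terms $\pm[c(V),c(V')]$. So integrals are independent of
the adapted bases, and they are invariant under $\GL_2(R)$. The
boundary of a square of~$X_0$ has integral
$[c(V),c(V')]+[c(V'),c(V)]=0$. Thus \emph{the cochain is a cocycle}.

\medbreak

Now let $k$ be any field and $D=k[x,x\inv]$. Write
$\vartheta=x\,d/dx$, and put
\begin{equation}
  \label{eq:symbol}
  [c,n] = \sum_{\alpha\in\bar k^\times}\ord_\alpha(c)\,
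  \frac{\vartheta n}{n}(\alpha) \ \in\ k/\bZ \ .
\end{equation}
The sum is the trace of $\vartheta n/n$ on the $k$-algebra $D/cD$, so
it lies in~$k$. Modulo~$\bZ$ it equals $\sum\alpha/(\alpha-\beta)$,
taken over the roots $\alpha$ of~$c$ and $\beta$ of~$n$ in
$\bar k^\times$, with multiplicities. Since
\begin{equation}
  \label{eq:reciprocity}
  \frac{\alpha}{\alpha-\beta}+\frac{\beta}{\beta-\alpha} = 1 \ ,
\end{equation}
formula~\eqref{eq:symbol} defines a symbol.

\begin{proposition}
  \label{prop:closed}
  For the symbol~\eqref{eq:symbol}, every closed path in~$X_0$ has
  integral zero.
\end{proposition}

\begin{proof}
  We deform a filling of the path until it lies in a core, and then
  specialise. Extension of~$k$ preserves the core and the conductors,
  so we may assume that $k$ is algebraically closed. We may also
  assume that the path is prepared and non-constant. It lies in a
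  product $X'\subset X$ of two finite subtrees. The complex~$X'$ is
  simply connected, and it contains the frames~$V'$ which occur in the
  integral.

  \smallbreak\noindent\emph{The deformation.}
  By~\eqref{eq:sandwich} there is an integer~$N_0$ such that, for all
  vertices of~$X'$ and all $2\times2$ matrices~$\nu$ over~$k$, the
  matrix $t^j\nu$ preserves~$Y^+$ if $j>N_0$, and preserves~$Y^-$ if
  $j<-N_0$. Choose three nilpotent matrices which form a basis of the
  traceless matrices over~$k$, and let $\nu_1,\dots,\nu_r$ be their
  products with the powers~$t^j$ for $|j|\leq N_0$. Put
  \begin{displaymath}
    h = \prod_{i=1}^r(1+s_i\nu_i) \ , \qquad
    B = k[s_1,\dots,s_r][x,x\inv] \ .
  \end{displaymath}
  For a vertex~$\cY$ of~$X'$ let $\cY^h$ be the diagram with entries
  $h(Y^-\tensor B)$, $M\tensor B$ and $Y^+\tensor B$. It specialises
  to~$\cY$ at $s=0$. Over any $B$-algebra which is a principal ideal
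  domain it yields a bundle, and adjacent vertices yield adjacent
  vertices. The construction~\eqref{eq:finite} gives a map~$P$ of
  finitely generated projective $B$-modules which computes the
  cohomology of~$\cY^h$ after any extension of scalars.

  Twist $\cY$ so that its degree is $-1$ or~$-2$. Then $P$ has index
  $1$ or~$0$, respectively. The support $Z\subseteq\mathrm{Spec}\,B$
  of its cokernel is the locus where the gap is at least~$3$, or at
  least~$2$, respectively.

  \smallbreak\noindent\emph{We claim that every irreducible component
    of~$Z$ through a point $(0,\alpha)$, where $\alpha\in k^\times$,
    has codimension at least~$2$ in the first case, and at least~$1$
    in the second.}
  Restrict to $x=\alpha$, and use~\eqref{eq:normal} at this prime. The
  type is $(a,-a-1)$ with $a\geq1$, or $(a,-a-2)$ with $a\geq0$. The
  space $H^0$ has the basis $e_1,te_1,\dots,t^ae_1$. The space $H^1$
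  has the basis $t\inv e_2,\dots,t^{-a}e_2$ in the first case, and
  there is one more vector $t^{-a-1}e_2$ in the second. Near $s=0$ we
  split off an invertible block from~$P$. What remains is a matrix
  $H^0\to H^1$ vanishing at $s=0$, whose linear term is
  $y\mapsto\sum s_i\nu_iy$. By the choice of~$N_0$, the map
  $H^0\to H^1$ induced by any traceless matrix over $k[t,t\inv]$ is
  also induced by a linear combination of the~$\nu_i$.

  In the first case consider the traceless matrices
  \begin{displaymath}
    e_1\mapsto(\sigma_1t^{-a}+\sigma_2t^{-a-1})e_2 \ , \qquad
    e_2\mapsto0 \ .
  \end{displaymath}
  They send $\sum_{i=0}^ay_it^ie_1$ to the vector with coordinates
  $\sigma_1y_{i-1}+\sigma_2y_i$, for $1\leq i\leq a$. This map is onto
  whenever $(\sigma_1,\sigma_2)\neq(0,0)$. So there is a plane in
  $s$-space on which the leading forms of the maximal minors have no
  common zero except the origin. The point $(0,\alpha)$ is therefore
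  isolated in the intersection of~$Z$ with this plane, and the claim
  follows. In the second case the matrix with
  $e_1\mapsto t^{-a-1}e_2$ and $e_2\mapsto0$ induces an isomorphism
  $H^0\to H^1$, so $Z$ is a proper subset of $\mathrm{Spec}\,B$.

  \smallbreak\noindent\emph{A second symbol.}
  Let $K$ be an algebraic closure of $k(s_1,\dots,s_r)$. Equip it with
  a real valuation, trivial on~$k$, for which the~$s_i$ have positive
  and rationally independent values. Let $\cO$ be the valuation ring
  and $\fm$ its maximal ideal; then $\cO/\fm=k$. Let $D'$ be the
  localisation of $K[x,x\inv]$ at the set of elements with no root
  in~$\cO^\times$. This is a principal ideal domain, whose non-zero
  primes correspond to the elements of~$\cO^\times$. The formula
  \begin{displaymath}
    [c,n]' = \sum_{\alpha\in\cO^\times}\ord_\alpha(c)\,
    \frac{\vartheta n}{n}(\alpha) \ \in\ K/(\bZ+\fm)
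  \end{displaymath}
  defines a symbol on~$D'$. This follows from~\eqref{eq:reciprocity}
  and the fact that $\alpha/(\alpha-\beta)\in\bZ+\fm$ whenever
  $\alpha\in\cO^\times$ and $\beta\in K\setminus\cO^\times$.

  For $\alpha\in\cO^\times$, the closure in $\mathrm{Spec}\,B$ of the
  $K$-valued point $(s,\alpha)$ has codimension at most~$1$, and it
  contains $(0,\bar\alpha)$, where $\bar\alpha\in k^\times$ is the
  residue of~$\alpha$. By the claim, every bundle~$\cY^h$ of odd
  degree therefore has all its gaps over~$D'$ equal to~$1$. A
  bundle~$\cY^h$ of even degree has $g_0=0$ over~$D'$, again by the
  claim. Its other gaps are at most~$2$, as it is adjacent to one of
  odd degree. Thus the deformation maps all of~$X'$ into the core
  over~$D'$. Since $X'$ is simply connected, the deformed path has
  integral zero for the second symbol.

  \smallbreak\noindent\emph{Specialisation.}
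  Let $V$ be a frame in~$X'$, twisted to have degree~$-2$. As $B$ is
  factorial, the determinant of~$P$ can be regarded as an element
  $\Delta_V\in B$. It is the conductor of the deformed frame
  over~$D'$, and it specialises to~$c(V)$ at $s=0$. So the roots of
  $\Delta_V$ in~$\cO^\times$ reduce to the roots of~$c(V)$
  in~$k^\times$, with multiplicities. If $[c(V),c(V')]$ is a term of
  our integral, then $c(V)$ and~$c(V')$ are coprime, and so
  $\Delta_{V'}$ takes values in~$\cO^\times$ at these roots. It
  follows that $[\Delta_V,\Delta_{V'}]'$ is the image of
  $[c(V),c(V')]$ under the injection $k/\bZ\to K/(\bZ+\fm)$. Summing
  over the terms shows that the original integral is zero.
\end{proof}

\section{The obstruction}

\begin{theorem}
  \label{thm:obstruction}
  Let $k$ be a field and $R=k[x,x\inv,t,t\inv]$. There is a surjective
  homomorphism
  \begin{displaymath}
    \Phi\colon\SL_2(R)\longrightarrow k/\bZ
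  \end{displaymath}
  which vanishes on $\E_2(R)$. Consequently, $\SL_2(R)=\E_2(R)$ if and
  only if $k$ is finite of prime order.
\end{theorem}

\begin{proof}
  For $\gamma\in\GL_2(R)$ let $\Phi(\gamma)$ be the integral of a path
  in~$X_0$ from $o$ to~$\gamma o$, for the symbol~\eqref{eq:symbol}.
  Such a path exists by Proposition~\ref{prop:core}, and its integral
  is independent of the choice by Proposition~\ref{prop:closed}. As
  integrals are additive and invariant, $\Phi$ is a homomorphism.

  The group $\GE_2(R)$ is generated by $\GL_2(D)$ and
  $\mathrm{diag}(1,t)$. For each of these generators~$\gamma$, both
  $o$ and~$\gamma o$ are adjacent to the trivial frame $\gamma F^2$.
  Hence $\Phi$ vanishes on $\GE_2(R)$, and $\Phi(\gamma)$ depends only
  on the label of the cusp of~$\gamma o$.

  Put $c=x-1$, and let $V$ be obtained from~$F^2$ by the move with
  $v=(1,0)$ and $w=(1,c)$. Its positive lattice is spanned by~$v$ and
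  $(0,t)=(tw-tv)/c$. Its negative lattice is spanned by~$tw$ and
  $(0,1)=(w-v)/c$. So $V$ lies in the core, its conductor is~$c$, and
  $tw/c,\,v/c$ is an adapted basis. Given $u\in k$, put $a=1+uc$. The
  vectors of~$\Lambda^+$ with coordinates $(1,0)$ and $(a,c)$ are
  regular. The path from the first modification through~$V$ to the
  second has integral $[c,a]=u$. The cusp of the first is spanned
  by~$w$, and so has the trivial label. The cusp of the second is
  spanned by the vector
  \begin{equation}
    \label{eq:example}
    \big(\,at+c,\ act\,\big) \ , \qquad c=x-1 \ ,\quad a=1+u(x-1) \ ,
  \end{equation}
  whose entries generate the unit ideal. Thus $\Phi(\gamma)=u$ for
  every $\gamma\in\SL_2(R)$ with first column~\eqref{eq:example}. This
  proves surjectivity, and it gives explicit non-elementary matrices
  whenever $u$ is not in the image of~$\bZ$. The last assertion
  follows from this and Theorem~\ref{thm:finite}.
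\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab}
P.~Abramenko, \emph{On finite and elementary generation of
  $\SL_2(R)$}, preprint (2008), arXiv:0808.1095.

\bibitem{BM}
S.~Bachmuth and H.~Y. Mochizuki, \emph{$E_2\neq SL_2$ for most Laurent
  polynomial rings}, Amer. J. Math. \textbf{104} (1982), 1181--1189.

\bibitem{BHS}
H.~Bass, A.~Heller and R.~G. Swan, \emph{The Whitehead group of a
  polynomial extension}, Publ. Math. Inst. Hautes \'Etudes Sci.
\textbf{22} (1964), 61--79.

\bibitem{BMS}
H.~Bass, J.~Milnor and J.-P. Serre, \emph{Solution of the congruence
  subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{33} (1967), 59--137.

\bibitem{BW}
K.-U. Bux and K.~Wortman, \emph{A geometric proof that
  $\SL_2(\bZ[t,t\inv])$ is not finitely presented}, Algebr. Geom.
Topol. \textbf{6} (2006), 839--852.

\bibitem{Co}
P.~M. Cohn, \emph{On the structure of the $GL_2$ of a ring}, Publ.
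Math. Inst. Hautes \'Etudes Sci. \textbf{30} (1966), 5--53.

\bibitem{GMV}
F.~Grunewald, J.~Mennicke and L.~Vaserstein, \emph{On the groups
  $SL_2(\bZ[x])$ and $SL_2(k[x,y])$}, Israel J. Math. \textbf{86}
(1994), 157--193.

\bibitem{Ha}
C.~C. Hanna, \emph{Subbundles of vector bundles on the projective
  line}, J. Algebra \textbf{52} (1978), 322--327.

\bibitem{HaM}
M.~Hazewinkel and C.~F. Martin, \emph{A short elementary proof of
  Grothendieck's theorem on algebraic vectorbundles over the
  projective line}, J. Pure Appl. Algebra \textbf{25} (1982),
207--211.

\bibitem{HM}
T.~H\"uttemann and T.~Montgomery, \emph{The algebraic $K$-theory of
  the projective line associated with a strongly $\bZ$-graded ring},
J. Pure Appl. Algebra \textbf{224} (2020).

\bibitem{Kn}
K.~P. Knudson, \emph{Homology and finiteness properties of
  $\SL_2(\bZ[t,t\inv])$}, Algebr. Geom. Topol. \textbf{8} (2008),
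2253--2261.

\bibitem{KM}
S.~Krsti\'c and J.~McCool, \emph{The non-finite presentability of
  $IA(F_3)$ and $GL_2(\bZ[t,t\inv])$}, Invent. Math. \textbf{129}
(1997), 595--606.

\bibitem{Li}
B.~Liehl, \emph{On the group $SL_2$ over orders of arithmetic type},
J. Reine Angew. Math. \textbf{323} (1981), 153--171.

\bibitem{Mi}
H.~Minkowski, \emph{Diophantische Approximationen}, Teubner, Leipzig,
1907.

\bibitem{Se}
J.-P. Serre, \emph{Trees}, Springer, Berlin, 1980.

\bibitem{Su}
A.~A. Suslin, \emph{On the structure of the special linear group over
  polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

\bibitem{Va}
L.~N. Vaserstein, \emph{On the group $SL_2$ over Dedekind rings of
  arithmetic type}, Math. USSR Sb. \textbf{18} (1972), 321--332.

\end{thebibliography}

\end{document}
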